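\documentclass[a4paper,leqno,12pt]{amsart}
\usepackage{amsmath,amssymb}
\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\proj}[1]{|#1\rangle\langle #1|}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Optimal quantum cost of approximating partition functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\hrule
\begin{scriptsize}
\subsection*{Abstract}
Given an energy function $E:\Omega\to\{0,\dots,h\}$ and reversible Markov chains with spectral gap $\delta$ for its Gibbs distributions, we approximate the partition function with relative error $\eps$ in
$$
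O\left(\frac{\sqrt{\ln|\Omega|\,\ln h}}{\eps\sqrt\delta}\right)
$$
steps of a quantum walk, and prove a black-box lower bound of the same order. The previous exponent of $\ln|\Omega|$ was $3/4$. The algorithm reads the free energy from a geometric phase. Its cost is given by a functional known from the approximation of stochastic integrals.
\newline\newline
\textit{Keywords}: Partition functions; Quantum walks; Simulated annealing; Regular sequences
\newline
\textit{Mathematics Subject Classification:} 68Q12; 68W25; 41A25
\end{scriptsize}

\smallskip
\hrule
\bigskip

\section{Introduction}

This paper determines how many steps of a quantum walk are needed to approximate a partition function. Let $\Omega$ be a set with $N$ elements, let $q:=\ln N$, and let $E:\Omega\to\{0,\dots,h\}$ have minimum $0$. For an inverse temperature $\beta\ge0$ put
$$
Z(\beta):=\sum_{x\in\Omega}e^{-\beta E(x)},\qquad \pi_\beta(x):=\frac{e^{-\beta E(x)}}{Z(\beta)}.
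$$
For every $\beta$ we are given a Markov chain which is reversible with respect to $\pi_\beta$ and has spectral gap at least $\delta$. We know that $Z(0)=N$, and we wish to compute $Z(b)$, for a given $b\in(0,\infty]$, with relative error $\eps$.

\bigskip

The problem has two main motivations.
\begin{enumerate}
\item[(a)] The number $Z(\infty)$ counts the zeros of $E$, for instance the proper colourings of a graph. Passing from $\beta=0$ to $\beta=\infty$ along a net of temperatures is the standard reduction of counting to sampling.
\item[(b)] It is a basic test of whether quantum computers accelerate Markov chain Monte Carlo quadratically in the size of the problem, and not only in the precision and the spectral gap.
\end{enumerate}

On the classical side, \v Stefankovi\v c, Vempala and Vigoda \cite{SVV} showed that $\widetilde O(q/\eps^2)$ samples from the Gibbs distributions suffice. Here $\widetilde O$ hides powers of $\ln(qh/\eps)$. After work of Huber \cite{Hub}, Kolmogorov \cite{Kol} obtained $O(q\ln h/\eps^2)$ samples. For non-adaptive nets see Guo, Liu, Yang, Yin and Zhang \cite{GLYYZ}.

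The quantum algorithm of Wocjan, Chiang, Nagaj and Abeyesinghe \cite{WCNA} takes $\widetilde O(q^2/(\eps\sqrt\delta))$ steps of Szegedy's walk \cite{Sze}. Montanaro \cite{Mon}, Harrow and Wei \cite{HW}, and Arunachalam et al.\ \cite{AHN} brought this down to $\widetilde O(q/(\eps\sqrt\delta))$. The best bound known to us is
$$
\widetilde O\left(\frac{q^{3/4}}{\eps\sqrt\delta}\right),
$$
due to Cornelissen and Hamoudi \cite{CH}. They estimate about $n=\sqrt q$ ratios $Z(\beta_i)/Z(\beta_{i-1})$ separately, each with almost no bias and with accuracy $\eps/\sqrt n$. This produces the factor $n^{3/2}$.

In the other direction, Chen and Nannicini \cite{CN} proved that $\Omega(1/\eps)$ reflections about coherent Gibbs states are necessary. A lower bound of order $\sqrt q/\eps$ for such reflections is reported in \cite[Section 10.35.1]{Sen}.

\bigskip

This leaves open whether the full quadratic speed-up, with the exponent $1/2$ of $q$, is possible. We show that it is. Our starting point is the functional
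$$
A(H,\tau)=\left(\sum_{i=1}^n\int_{\beta_{i-1}}^{\beta_i}(\beta_i-\beta)H^2(\beta)\,d\beta\right)^{\frac12},\qquad \tau=(\beta_i)_{i=0}^n,
$$
which measures the discretization error of certain stochastic integrals. For increasing $H$, Sepp\"al\"a \cite[Theorem 2.3]{Sep} proved that $\sup_n\sqrt n\inf_\tau A(H,\tau)$ is comparable to $\int H$. The upper bound comes from regular sequences, that is, from nets which divide an integral into equal parts.

We take $H^2(\beta)$ to be the variance of $E$ under $\pi_\beta$. Theorem \ref{net} says that every sufficiently fine net yields a quantum algorithm whose cost is of order
$$
\frac{1+\sqrt n\,A(H,\tau)}{\eps\sqrt\delta}.
$$
By Sepp\"al\"a's argument, this stays bounded along a regular sequence. We may therefore refine the net until the discretization error is negligible, without paying for the additional temperatures. No ratio is measured on the way. Instead, a state is transported along the curve $\beta\mapsto\pi_\beta^{1/2-\ii\kappa}$, where $\kappa\ln Z$ appears as a geometric phase in the sense of Berry \cite{Ber}.

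Theorem \ref{main} gives the resulting worst-case cost,
$$
O\left(\frac{\sqrt{q\ln h}}{\eps\sqrt\delta}\right),
$$
together with a matching lower bound. The algorithm keeps the temperature in a quantum register. If each walk step has to use a single temperature, as in the papers above, then Theorem \ref{fixed} gives the same bound up to logarithmic factors.

Several tools come from elsewhere. The transport is carried out by a transducer in the sense of Belovs, Jeffery and Yolcu \cite{BJY}. That a path of eigenstates can be traversed at a cost nearly proportional to its length is due to Boixo, Knill and Somma \cite{BKS}; here we must also preserve the phase, and we lose no logarithm. The lower bound combines a tilting of the energy levels in the spirit of \cite{Kol}, Zhandry's purified oracles \cite{Zha}, and the hybrid argument \cite{BBBV}.

\bigskip

Section 2 contains the model and the statements, and Section 3 the proofs. In Section 4 we apply the results to graph colourings and to the Ising model.

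\section{Results}

Throughout, $N\ge8$, $h\ge2$ and $\eps,\delta\in(0,1]$. The letters $c$ and $C$ denote positive absolute constants which may change from line to line. An \emph{instance} consists of a function $E$ as above and of transition matrices $P_\beta$, $\beta\in[0,\infty)$. Each $P_\beta$ is reversible with respect to $\pi_\beta$, and its second largest eigenvalue is at most $1-\delta$.

\begin{definition}\label{model}
Add a symbol $\bot$ to $\Omega$, put $E(\bot):=0$, and let $\mathcal K:=\mathbb C^{\Omega\cup\{\bot\}}\otimes\mathbb C^{\Omega\cup\{\bot\}}$. The \emph{walk oracle} on $\mathcal K$ is
$$
O_\beta:=I-\sum_{x\in\Omega}\proj x\otimes\proj{w_x},\qquad
w_x:=\ket\bot-\sum_{y\in\Omega}\sqrt{P_\beta(x,y)}\,\ket y.
$$
The \emph{energy oracle} is $O_E\ket{x,e}:=\ket{x,e\oplus E(x)}$. A \emph{query} is a finite sum $\sum_i\proj i\otimes O^{(i)}$ in which each $O^{(i)}$ is $I$, $O_E$ or some $O_\beta$. An \emph{algorithm} is a circuit of queries and of unitaries independent of the instance, followed by a measurement.

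An algorithm \emph{estimates} $Z(b)$ if its output is within $\eps$ of $\ln Z(b)$ with probability at least $2/3$. We let $Q(N,h,\delta,\eps)$ be the least number of queries of an algorithm which estimates $Z(\infty)$ for all instances.
\end{definition}

\begin{remark}
The reflection $O_\beta$ exchanges $\ket{x,\bot}$ and $\sum_y\sqrt{P_\beta(x,y)}\ket{x,y}$. It is obtained from one call to any circuit which prepares these transition amplitudes and one call to its inverse. Conversely, a step of Szegedy's walk costs a constant number of calls to $O_\beta$. For the Glauber and Metropolis chains, the transition probabilities are explicit functions of $\beta$, so one circuit serves all temperatures.
\end{remark}

\begin{definition}
For $b\in(0,\infty)$ let $\mathcal T_n(b)$ be the set of nets $\tau=(\beta_i)_{i=0}^n$ with $0=\beta_0<\dots<\beta_n=b$. Write $\Delta_i:=\beta_i-\beta_{i-1}$ and $\|\tau\|_\infty:=\max_i\Delta_i$. We put
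$$
H(\beta):=\sqrt{\operatorname{Var}_{\pi_\beta}(E)}=\sqrt{(\ln Z)''(\beta)}
$$
and define $A(H,\tau)$ as in the introduction.
\end{definition}

\begin{theorem}\label{net}
Let $\tau\in\mathcal T_n(b)$ and $L\ge1$ satisfy
\begin{equation}\label{mesh}
\left(\sqrt n+\frac{L}{\eps\sqrt\delta}\right)h\|\tau\|_\infty\le10^{-6}\eps.
\end{equation}
Then there is an algorithm with at most $CL/(\eps\sqrt\delta)$ queries which estimates $Z(b)$ for every instance with
$$
\sqrt n\,A(H,\tau)\le L.
$$
\end{theorem}

\begin{remark}
By Lemma \ref{regular} below, the best value of $\sqrt nA(H,\tau)$ over fine nets is comparable to $\int_0^bH(\beta)\,d\beta$. This integral is known as the thermodynamic length \cite{Cro}. The algorithm does not know $H$, but we shall see that a single net is good enough for all instances.
\end{remark}

The main result of the paper is

\begin{theorem}\label{main}
The following holds.
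\begin{enumerate}
\item For every $b\in(0,\infty]$ there is an algorithm which estimates $Z(b)$ for all instances with at most
$$
C\,\frac{\sqrt{q\ln h}}{\eps\sqrt\delta}
$$
queries.
\item If $N$ exceeds an absolute constant, $q^{2/3}\le h\le N$ and $\eps,\delta\ge N^{-1/80}$, then
$$
Q(N,h,\delta,\eps)\ge c\,\frac{\sqrt{q\ln h}}{\eps\sqrt\delta}.
$$
\end{enumerate}
\end{theorem}

\begin{remark}
Some restriction on $\eps$ and $\delta$ is necessary in (2), since $N$ queries reveal $E$. If $P_\beta(x,y)=\pi_\beta(y)$, then $\delta=1$, and $O_\beta$ allows one both to prepare $\sum_x\sqrt{\pi_\beta(x)}\ket x$ and to reflect about it. The proof of (2) for $\delta=1$ uses exactly these chains. It therefore also gives the lower bound $c\sqrt{q\ln h}/\eps$ for the total number of preparations, reflections and energy queries.
\end{remark}

The exponent $1/2$ does not depend on superpositions of temperatures.

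\begin{theorem}\label{fixed}
Suppose that each query may involve only one temperature, which may depend on the outcomes of earlier measurements. Then, for every $b\in(0,\infty]$, one can estimate $Z(b)$ with $\widetilde O(\sqrt q/(\eps\sqrt\delta))$ queries.
\end{theorem}

\section{Proof}

We prove Theorems \ref{net}, \ref{main} and \ref{fixed} in this order. We identify $\mathbb C^\Omega$ with the subspace $\mathbb C^\Omega\otimes\ket\bot$ of $\mathcal K$ and denote the orthogonal projection onto it by $\Pi$. Functions of $E$ act on the first factor of $\mathcal K$. Put
$$
\phi_\beta:=\sqrt{\pi_\beta}\in\mathbb C^\Omega,\qquad
W_\beta:=(2\Pi-I)\,O_\beta\,\mathrm{SWAP}\,O_\beta.
$$

Theorem \ref{net} rests on three lemmas. The first is a form of the observation in \cite{BJY} that a quantum walk is a transducer.

\begin{lemma}\label{walk}
One has $W_\beta\phi_\beta=\phi_\beta$. For every $d\in\mathbb C^\Omega$ orthogonal to $\phi_\beta$ there is $z\in\mathcal K$ with
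$$
\Pi z=d,\qquad W_\beta z=z-2d,\qquad \|z\|^2\le\frac2\delta\|d\|^2.
$$
\end{lemma}

\begin{proof}
The operator $U:=O_\beta\,\mathrm{SWAP}\,O_\beta$ is unitary and self-adjoint. Its compression $D$ to $\mathbb C^\Omega$ has the entries $\sqrt{P_\beta(x,y)P_\beta(y,x)}$. By reversibility, $D$ is similar to $P_\beta$ and $D\phi_\beta=\phi_\beta$. As $U$ preserves the norm, we get $U\phi_\beta=\phi_\beta$, and the first claim follows.

On the orthogonal complement of $\phi_\beta$ in $\mathbb C^\Omega$ we have $I-D\ge\delta$. Let $g:=(I-D)^{-1}d$ and $z:=(I-U)g$. Then $\Pi z=d$ and $Uz=-z$, so that $W_\beta z=z-2d$. Finally,
$$
\|z\|^2=2\langle g,(I-D)g\rangle=2\langle d,(I-D)^{-1}d\rangle\le\frac2\delta\|d\|^2.
$$
\end{proof}

The second lemma moves a vector along an arbitrary path by a matrix which does not depend on the path. The space $\mathbb C^{n+1}$, with basis $\ket0,\dots,\ket n$, will be called the \emph{clock}.

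\begin{lemma}\label{cascade}
For $a>0$ and $n\in\mathbb N$ there is an orthogonal matrix $\mathsf C$ of order $n+1$ such that, for all $\psi_0,\dots,\psi_n\in\mathbb C^\Omega$,
$$
(\mathsf C\otimes I)\Big(\ket0\psi_0+\sum_{i=1}^n\ket iu_i^+\Big)=\ket0\psi_n+\sum_{i=1}^n\ket iu_i^-,
$$
where
$$
u_i^\pm:=\frac a2(\psi_i+\psi_{i-1})\pm\frac1{2a}(\psi_i-\psi_{i-1}).
$$
\end{lemma}

\begin{proof}
Let $r:=(1-a^2)/(1+a^2)$ and $s:=2a/(1+a^2)$. Then $r^2+s^2=1$ and
$$
su_i^+=\psi_i-r\psi_{i-1},\qquad su_i^-=\psi_{i-1}-r\psi_i.
$$
Hence $\left(\begin{smallmatrix}r&s\\ s&-r\end{smallmatrix}\right)$ maps $(\psi_{i-1},u_i^+)$ to $(\psi_i,u_i^-)$. Let $\mathsf C$ apply this matrix to the coordinates $0$ and $i$, successively for $i=1,\dots,n$.
\end{proof}

The third lemma is the implementation of a perturbed transducer. We include its short proof.

\begin{lemma}\emph{\cite{BJY}}\label{iterate}
Let $\mathsf S$ be a unitary on $\mathbb C^{n+1}\otimes\mathcal K$. Suppose that $\xi,\xi'\in\ket0\otimes\mathcal K$, that $v$ is orthogonal to $\ket0\otimes\mathcal K$, and that
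$$
\|\mathsf S(\xi+v)-(\xi'+v)\|\le\eta.
$$
Let $T\in\mathbb N$ and let $\omega$ be the uniform superposition on $\mathbb Z/T\mathbb Z$. Then a circuit with $T$ controlled calls to $\mathsf S$, whose other gates depend only on $T$ and $n$, maps $\omega\otimes\xi$ to a vector within distance $2\|v\|/\sqrt T+\sqrt T\eta$ of $\omega\otimes\xi'$.
\end{lemma}

\begin{proof}
Call the new register the counter. One round applies $\mathsf S$ if the counter is $0$, and then adds $1$ to the counter if the clock is $0$. With $\ket T=\ket0$, put
$$
\Xi_t:=\frac1{\sqrt T}\Big(\sum_{j=1}^t\ket j\xi'+\sum_{j=t+1}^T\ket j\xi+\ket0v\Big),\qquad 0\le t\le T.
$$
For $t<T$, a round maps $\Xi_t$ to within $\eta/\sqrt T$ of $\Xi_{t+1}$. The vectors $\Xi_0$ and $\Xi_T$ are at distance $\|v\|/\sqrt T$ from $\omega\otimes\xi$ and $\omega\otimes\xi'$, respectively. So $T$ rounds have the required effect.
\end{proof}

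Note that the vector $v$ appears only in the analysis and is never prepared.

\begin{proof}[Proof of Theorem \emph{\ref{net}}]
Up to its sign, $(H^2)'$ is the third central moment of $E$. Thus $|(H^2)'|\le hH^2$, and
\begin{equation}\label{slow}
H^2(\beta')\le2H^2(\beta)\quad\text{whenever }h|\beta-\beta'|\le\tfrac12.
\end{equation}
We fix the parameters
$$
K:=\frac{13}\eps,\quad B:=\frac{KL}{\sqrt\delta},\quad a:=\sqrt{\frac Bn},\quad T:=\lceil4800B\rceil,\quad \rho:=Kh\|\tau\|_\infty.
$$
By \eqref{mesh} we have $h\|\tau\|_\infty\le1/2$ and $(B+\sqrt n)\rho\le1/2000$.

\smallskip
\emph{Step 1: the curve.} Fix $\kappa\in[0,4\pi/\eps]$ and put $\lambda:=\ii\kappa-\frac12$, so that $|\lambda|\le K$. Consider the unit vectors
$$
\psi(\beta):=e^{\ii\kappa(\ln Z(\beta)-q)}\,e^{\ii\kappa\beta E}\phi_\beta.
$$
Then $\psi(0)=\phi_0$ is the uniform superposition. With $\bar E_\beta:=E-\mathbb E_{\pi_\beta}E$, differentiation gives
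$$
\psi'=\lambda\bar E_\beta\psi,\qquad \psi''=\big(\lambda^2\bar E_\beta^2+\lambda H^2(\beta)\big)\psi.
$$
Consequently $\langle\psi,\psi'\rangle=0$, $\|\psi'\|\le KH\le Kh$ and $\|\psi''\|\le2K^2h^2$.

Put $\psi_i:=\psi(\beta_i)$ and $d_i:=\Delta_i\psi'(\beta_{i-1})$. Then $d_i$ is orthogonal to $\psi_{i-1}$, and
\begin{equation}\label{taylor}
\|\psi_i-\psi_{i-1}\|\le\rho,\qquad\|\psi_i-\psi_{i-1}-d_i\|\le\rho^2.
\end{equation}
Moreover, \eqref{slow} implies
\begin{equation}\label{energy}
\sum_{i=1}^n\|d_i\|^2\le K^2\sum_{i=1}^n\Delta_i^2H^2(\beta_{i-1})\le4K^2A^2(H,\tau).
\end{equation}

\emph{Step 2: the transport.} Let $\widetilde W_i:=e^{\ii\kappa\beta_{i-1}E}\,W_{\beta_{i-1}}\,e^{-\ii\kappa\beta_{i-1}E}$. With $\mathsf C$ from Lemma \ref{cascade}, define
$$
\mathsf S:=\big(\mathsf C\otimes\Pi+I\otimes(I-\Pi)\big)\Big(\proj0\otimes I+\sum_{i=1}^n\proj i\otimes\widetilde W_i\Big).
$$
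This unitary costs two walk queries and four energy queries, also when $\kappa$ is read from a quantum register.

Since functions of $E$ commute with $\Pi$, Lemma \ref{walk} shows that $\widetilde W_i\psi_{i-1}=\psi_{i-1}$. It also provides vectors $z_i$ with
$$
\Pi z_i=d_i,\qquad\widetilde W_iz_i=z_i-2d_i,\qquad\|z_i\|^2\le\frac2\delta\|d_i\|^2.
$$
Set
$$
v_i:=a\psi_{i-1}-\frac{z_i}{2a},\qquad v:=\sum_{i=1}^n\ket iv_i,\qquad \tilde u_i^\pm:=a\psi_{i-1}\pm\frac{d_i}{2a}.
$$
As $z_i$ is orthogonal to $\psi_{i-1}$, inequality \eqref{energy} gives
\begin{equation}\label{catalyst}
\|v\|^2=na^2+\frac1{4a^2}\sum_{i=1}^n\|z_i\|^2\le B+\frac{2K^2}{B\delta}\,nA^2(H,\tau)\le3B.
\end{equation}

We have $\widetilde W_iv_i=v_i+d_i/a$. In other words, $\widetilde W_i$ leaves the component $(I-\Pi)v_i$ as it is and replaces $\Pi v_i=\tilde u_i^-$ by $\tilde u_i^+$. By \eqref{taylor}, the vectors $u_i^\pm$ of Lemma \ref{cascade} satisfy
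$$
\|u_i^\pm-\tilde u_i^\pm\|\le\frac{a\rho}2+\frac{\rho^2}{2a}.
$$
Using this once for each sign, we obtain from Lemma \ref{cascade} that
$$
\big\|\mathsf S(\ket0\psi_0+v)-(\ket0\psi_n+v)\big\|\le\eta:=\sqrt n\Big(a\rho+\frac{\rho^2}a\Big)=\frac{B\rho+n\rho^2}{\sqrt B}.
$$
By \eqref{catalyst} and $\sqrt T\le70\sqrt B$, the circuit of Lemma \ref{iterate} therefore maps $\phi_0$ to $\psi(b)$, and restores the clock and the counter, with an error of at most
$$
2\sqrt{\frac{3B}T}+70(B\rho+n\rho^2)\le\frac1{20}+\frac{70}{2000}<\frac1{10}.
$$
Two more queries apply $e^{-\ii\kappa bE}$. Altogether, with $F:=q-\ln Z(b)\in[0,q]$, we have implemented
\begin{equation}\label{phase}
\phi_0\longmapsto e^{-\ii\kappa F}\phi_b
\end{equation}
with error at most $1/10$ and with $6T+2$ queries.

\smallskip
\emph{Step 3: reading the phase.} Let $M$ be the power of two in $[4q/\eps,8q/\eps)$. Prepare a further register in the state $M^{-1/2}\sum_{j=0}^{M-1}\ket j$. Run the circuit once, with $\kappa=\pi j/(2q)$ controlled by $j$. The result is within $1/10$ of a product state whose new factor is
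$$
\frac1{\sqrt M}\sum_{j=0}^{M-1}e^{-2\pi\ii jF/(4q)}\ket j.
$$
Measuring this factor in the Fourier basis gives an integer $k$ with $|k-MF/(4q)|\le1$, with probability at least $8/\pi^2$ \cite[Section 5]{CEMM}. Hence $q-4qk/M$ is within $\eps$ of $\ln Z(b)$ with probability at least $8/\pi^2-1/10>2/3$.
\end{proof}

The next lemma adapts \cite[Lemmas 3.1 and 3.2]{Sep}. Slow variation takes the place of monotonicity, and the net may be generated by a function other than $H$.

\begin{lemma}\label{regular}
Let $G:[0,b]\to(0,\infty)$ be such that $\ln G$ is $h$-Lipschitz, and let $I_G:=\int_0^bG$. Define $\tau^n\in\mathcal T_n(b)$ by $\int_0^{\beta_i}G=iI_G/n$. Then $\|\tau^n\|_\infty\le I_G/(n\min G)$. As soon as $h\|\tau^n\|_\infty\le1/2$, one has
$$
nA^2(H,\tau^n)\le2I_G\int_0^b\frac{H^2(\beta)}{G(\beta)}\,d\beta.
$$
Conversely, $\int_0^bH\le2\sqrt nA(H,\tau)$ for every $\tau\in\mathcal T_n(b)$ with $h\|\tau\|_\infty\le1/2$.
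\end{lemma}

\begin{proof}
The bound for $\|\tau^n\|_\infty$ is immediate. For $\beta\in[\beta_{i-1},\beta_i]$ we have
$$
(\beta_i-\beta)G(\beta)\le2\int_\beta^{\beta_i}G\le\frac{2I_G}n.
$$
Multiplying by $H^2/G$ and integrating gives the upper bound. For the converse, the Cauchy--Schwarz inequality and \eqref{slow} yield
$$
\Big(\int_0^bH\Big)^2\le n\sum_{i=1}^n\Delta_i^2\max_{[\beta_{i-1},\beta_i]}H^2\le4nA^2(H,\tau).
$$
\end{proof}

Unless $E$ is constant, the choice $G=H$ is allowed and gives $\sqrt nA(H,\tau^n)\le\sqrt2\int_0^bH$. We now choose a function $G$ which does not depend on the instance. Its nets are first roughly equidistant and then roughly geometric, like the non-adaptive schedules of \cite{BSVV,SVV}.

\begin{proof}[Proof of Theorem \emph{\ref{main} (1)}]
Let $y(\beta):=\ln(Z(\beta)/Z(\infty))$. Since $Z(\infty)\ge1$ and $Z(\beta)-Z(\infty)\le Ne^{-\beta}$, we have
$$
0\le y(\beta)\le\min\{q,e^{q-\beta}\}.
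$$
Thus replacing $b$ by $\min\{b,q+\ln(2/\eps)\}$ changes $\ln Z(b)$ by at most $\eps/2$. We make this replacement and work with accuracy $\eps/2$. Put
$$
w(\beta):=\frac{(q+h\beta)(q+\beta)}{qh},\qquad G:=\frac1w.
$$
Then $|(\ln G)'|\le(h+1)/q\le h$, because $q\ge2$, and
\begin{equation}\label{primitive}
\int_0^\beta G=\frac h{h-1}\ln\frac{q+h\beta}{q+\beta}\le2\ln h.
\end{equation}
We have $H^2=y''$ and $|y'(0)|\le h$, and both $y$ and $y'$ decay exponentially. Two integrations by parts give
\[
\begin{split}
\int_0^\infty wH^2&=w(0)|y'(0)|+w'(0)y(0)+\frac2q\int_0^\infty y\\
&\le q+\frac32q+\frac2q(q^2+1)\le5q.
\end{split}
\]
By Lemma \ref{regular}, the nets generated by $G$ satisfy
$$
\sqrt nA(H,\tau^n)\le L:=\sqrt{20\,q\ln h}
$$
for all large $n$ and all instances. Since $\|\tau^n\|_\infty\le2w(b)\ln h/n$, condition \eqref{mesh} also holds for large $n$. Theorem \ref{net} completes the proof.
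\end{proof}

\begin{remark}
The operations between the queries are simple. One can take for $n$ a power of two which is polynomial in $q,h,1/\eps,1/\delta$, and \eqref{primitive} gives the points $\beta_i$ in closed form. Besides $\mathcal K$, the registers above have $O(\ln(qh/(\eps\delta)))$ qubits.

The matrix $\mathsf C$ is a product of $2\log_2n+1$ multiply controlled one-qubit gates. To see this, let $u_1,u_2$ and $y_1,y_2$ be the contents of two consecutive clock positions before and after their steps in Lemma \ref{cascade}. A direct computation shows that $y_2-ry_1=u_1-ru_2$. On position $0$ and the remaining coordinate, the two steps act as one step with parameter $r^2$, input $(ru_1+u_2)/\sqrt{1+r^2}$ and output $(y_1+ry_2)/\sqrt{1+r^2}$. So two gates on the last bit of the clock reduce $n$ to $n/2$.
\end{remark}

The lower bound needs two further lemmas. In both we assume the hypotheses of Theorem \ref{main} (2), with $N$ sufficiently large. For a probability measure $\nu$ on $\{0,\dots,h\}$, let $\nu_\beta$ be the probability measure proportional to $\nu(e)\exp(-\beta e)$.

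\begin{lemma}\label{pair}
There are probability measures $\mu,\mu'$ on $\{0,\dots,h\}$ with a common support $\Sigma\ni0$, and a number $0<\theta\le C\eps/\sqrt{q\ln h}$, such that
\begin{enumerate}
\item[(i)] $\mu(e),\mu'(e)\ge N^{-1/4}$ for all $e\in\Sigma$,
\item[(ii)] $\ln\mu'(0)-\ln\mu(0)\ge4\eps$,
\item[(iii)] $\big\|\sqrt{\mu_\beta}-\sqrt{\mu'_\beta}\big\|\le C\theta$ for all $\beta\ge0$,
\item[(iv)] $\|\sqrt\mu-\sqrt{\mu'}\|\le C\theta\sqrt\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $J:=\lfloor(\ln h)/20\rfloor$, $k:=\lfloor\sqrt{q/(20J)}\rfloor$ and $\ell:=2kJ$. Our assumptions give
$$
J,k\ge1,\qquad \frac q{80}\le k^2J\le\frac q{20},\qquad\ell\ge c\sqrt{q\ln h}.
$$
For $j\ge1$ define
$$
g_j:=2^{\lfloor(j-1)/k\rfloor},\qquad e_j:=g_1+\dots+g_j,\qquad\alpha_j:=\sum_{i=j}^\infty\frac1{g_i},
$$
and let $e_0:=0$. Then $k\le\alpha_jg_j\le2k$ and $e_\ell\le k4^J\le\sqrt q\,h^{1/10}\le h$. On $\Sigma:=\{e_0,\dots,e_\ell\}$ we define $\mu$ and $\mu'$ by
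$$
\frac{\mu(e_j)}{\mu(e_{j-1})}=\exp(\alpha_jg_j),\qquad\mu'(e_j)\propto\mu(e_j)\exp(\theta f(j)),
$$
where $f(j):=\max\{\ell/2-j,0\}$ and $\theta:=10\eps/\ell\le1/2$.

Fix $\beta$, and let $p$ be the number of $j\in\{1,\dots,\ell\}$ with $\alpha_j>\beta$. Consider
$$
\ln\frac{\mu_\beta(e_j)}{\mu_\beta(e_{j-1})}=(\alpha_j-\beta)g_j.
$$
Since $\alpha_j-\alpha_{j+1}=1/g_j$ and $(g_j)$ is non-decreasing, this number is at least $1$ for $j<p$, positive for $j=p$, non-positive for $j=p+1$, and at most $-1$ for $j>p+1$. Therefore $\mu_\beta(e_j)\le\exp(1-|j-p|)$. Normalizing a vector at most doubles its distance from a given unit vector, so
\begin{equation}\label{hellinger}
\Big\|\sqrt{\mu_\beta}-\sqrt{\mu'_\beta}\Big\|^2\le4\sum_{j=0}^\ell\mu_\beta(e_j)\Big(\exp\big(\tfrac\theta2(f(j)-f(p))\big)-1\Big)^2.
\end{equation}
As $f$ is $1$-Lipschitz, this proves (iii).

For $\beta=0$ we have $p=\ell$ and $f(p)=0$. If $j\le\ell/2$, then
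$$
\mu(e_j)\le\exp(-k(\ell-j))\le\exp(-k^2J-f(j))\le\delta\exp(-f(j)).
$$
Inserted in \eqref{hellinger}, this gives (iv). It also gives
$$
1\le\sum_j\mu(e_j)\exp(\theta f(j))\le1+C\theta.
$$
Since $\theta f(0)=5\eps$ and $\ell$ is large, we obtain (ii) and $\mu'\ge\mu/2$. Finally, $\mu(e_\ell)\ge1/2$, and hence $\mu(e_j)\ge\frac12\exp(-2k\ell)\ge\frac12N^{-1/5}$. This proves (i).
\end{proof}

For $\nu\in\{\mu,\mu'\}$ we form a random input as follows. The energies $E(x)$, $x\in\Omega$, are independent with law $\nu$, and
$$
P_\beta(x,y):=(1-\delta)\mathbf 1_{x=y}+\delta\pi_\beta(y).
$$
These chains are reversible and have gap $\delta$. Put $\gamma:=N^{-1/4}$. Let $\mathcal G$ be the event that every $e\in\Sigma$ occurs between $(1-\gamma)N\nu(e)$ and $(1+\gamma)N\nu(e)$ times. On $\mathcal G$ we have $\min E=0$, so the input is an instance; the oracles are well defined also outside $\mathcal G$. Chernoff's inequality and (i) give
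\begin{equation}\label{chernoff}
\mathbb P(\mathcal G^c)\le2N^{1/4}\exp(-N^{1/4}/3).
\end{equation}

\begin{lemma}\label{hybrid}
For an algorithm with $T\le N^{1/10}$ queries, the laws of the output under $\nu=\mu$ and under $\nu=\mu'$ have total variation distance at most
$$
C\big(T\theta\sqrt\delta+T^2\gamma\big).
$$
\end{lemma}

\begin{proof}
We store $E$ in an additional register $\mathcal D:=(\mathbb C^\Sigma)^{\otimes\Omega}$ with initial state $(\sqrt\nu)^{\otimes\Omega}$, and let the oracles be controlled by this register. The law of the output is unchanged.

Let $\mathcal D_m$ be the span of the product vectors in which all but at most $m$ factors equal $\sqrt\nu$. We use the same symbol for its tensor product with other registers. An operator acting on one factor of $\mathcal D$ maps $\mathcal D_m$ into $\mathcal D_{m+1}$. Below, $m\le2T+2$, and all bounds are uniform in $\beta$.

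\smallskip
\emph{Step 1: an approximate walk oracle.} Let $\Lambda$ be the multiplication operator on $\mathbb C^\Sigma$ given by $\Lambda(e):=\sqrt{\nu_\beta(e)/\nu(e)}$. Then $\|\Lambda\|\le N^{1/8}$ by (i). Define
$$
\tilde\phi:=\frac1{\sqrt N}\sum_{y\in\Omega}\Lambda(E(y))\ket y,\qquad
\tilde w_x:=\ket\bot-\sqrt{1-\delta}\,\ket x-\sqrt\delta\,\tilde\phi,
$$
and let $\widetilde O_\beta$ be the operator $O_\beta$ with $\tilde w_x$ in place of $w_x$.

The vector $\tilde\phi$ is a positive multiple of $\sqrt{\pi_\beta}$. On $\mathcal G$ we have $\big|\|\tilde\phi\|^2-1\big|\le\gamma$ and $\pi_\beta(x)\le2N^{-3/4}$. It follows that
$$
\|w_x-\tilde w_x\|\le\|\tilde\phi-\sqrt{\pi_\beta}\|+\sqrt{\pi_\beta(x)}\le C\gamma.
$$
So $\|O_\beta-\widetilde O_\beta\|\le C\gamma$ for $E\in\mathcal G$. For all other $E$ this norm is at most $CN^{1/4}$.

Extend $\sqrt\nu$ to an orthonormal basis of $\mathbb C^\Sigma$, and expand $\xi\in\mathcal D_m$ in the product basis. By the Cauchy--Schwarz inequality, the component $\xi_E$ belonging to a fixed function $E$ satisfies
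$$
\|\xi_E\|^2\le\|\xi\|^2\sum_{\substack{S\subset\Omega\\|S|\le m}}\ \prod_{x\notin S}\nu(E(x))\le N^{2m}\,\mathbb P(E)\,\|\xi\|^2.
$$
Here we used (i) and the fact that there are at most $(N+1)^m$ sets $S$. Summing over $E\notin\mathcal G$ and applying \eqref{chernoff}, we conclude that
\begin{equation}\label{approx}
\|(O_\beta-\widetilde O_\beta)\xi\|\le C\gamma\|\xi\|\quad\text{for }\xi\in\mathcal D_m.
\end{equation}

Write $\Lambda^{(y)}$ for $\Lambda$ acting on the factor $y$. Define operators from $\mathcal D$ to $\mathbb C^{\Omega\cup\{\bot\}}\otimes\mathcal D$ by
$$
\Phi:=\frac1{\sqrt N}\sum_{y\in\Omega}\ket y\otimes\Lambda^{(y)},\qquad
Y_x:=\big(\ket\bot-\sqrt{1-\delta}\,\ket x\big)\otimes I-\sqrt\delta\,\Phi.
$$
Then $\widetilde O_\beta=I-\sum_x\proj x\otimes Y_xY_x^*$. In particular, $\widetilde O_\beta$ maps $\mathcal D_m$ into $\mathcal D_{m+2}$. Also, $O_E$ maps $\mathcal D_m$ into $\mathcal D_{m+1}$. By \eqref{approx} and induction, the state after $t$ queries lies within $Ct\gamma$ of $\mathcal D_{2t}$.

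\smallskip
\emph{Step 2: comparison of the two runs.} Let $R$ be the plane rotation which takes $\sqrt{\mu'}$ to $\sqrt\mu$. By (iv), $\|R-I\|\le C\theta\sqrt\delta$. We conjugate the run with $\nu=\mu'$ by $R^{\otimes\Omega}$, and mark its conjugated operators by primes. The law of its output does not change. The two runs now have the same initial state and the same spaces $\mathcal D_m$.

For each queried point $x$, the energy oracle acts on only one factor of $\mathcal D$. Therefore
$$
\|O_E-O_E'\|\le2\|R-I\|\le C\theta\sqrt\delta.
$$
Next let $\Gamma:=\Lambda-\Lambda'$. Then $\|\Gamma\|\le2N^{1/8}$, and (iii) gives
$$
\|\Gamma\sqrt\mu\|=\Big\|\sqrt{\mu_\beta}-R\sqrt{\mu_\beta'}\Big\|\le C\theta.
$$
Let $p_y$ project the factor $y$ onto the orthogonal complement of $\sqrt\mu$. For a unit vector $\xi\in\mathcal D_m$ we have $\sum_y\|p_y\xi\|^2\le m$, and so
\[
\begin{split}
\|(\Phi-\Phi')\xi\|^2&=\frac1N\sum_y\|\Gamma^{(y)}\xi\|^2
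\le\frac2N\sum_y\big(\|\Gamma\sqrt\mu\|^2+\|\Gamma\|^2\|p_y\xi\|^2\big)\\
&\le C(\theta^2+mN^{-3/4})\le C(\theta^2+\gamma^2).
\end{split}
\]
The same computation with $\Lambda$ in place of $\Gamma$ gives $\|\Phi\xi\|\le C$, and hence $\|\Phi'\xi\|\le C$. The adjoints map $\mathcal D_{m-1}$ into $\mathcal D_m$, so by duality they obey the same bounds on $\mathcal D_{m-1}$. Now $Y_x-Y_x'=-\sqrt\delta(\Phi-\Phi')$ and
$$
Y_xY_x^*-Y_x'Y_x'^*=(Y_x-Y_x')Y_x^*+Y_x'(Y_x-Y_x')^*.
$$
We combine this with \eqref{approx} for both runs. Since a query is a direct sum of oracles, every query $O$ satisfies
$$
\|(O-O')\xi\|\le C(\theta\sqrt\delta+\gamma)\|\xi\|\quad\text{for }\xi\in\mathcal D_{2T}.
$$

Let $\Psi_t$ be the state of the first run just before query number $t+1$. By Step 1, the two versions of this query differ on $\Psi_t$ by at most $C(\theta\sqrt\delta+\gamma+t\gamma)$. Both runs are unitary, so the distance of their final states is at most the sum of these numbers over $t<T$. This distance bounds the total variation distance of the outputs.
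\end{proof}

\begin{proof}[Proof of Theorem \emph{\ref{main} (2)}]
Suppose that an algorithm estimates $Z(\infty)$ with $T$ queries. Since $\sqrt{q\ln h}/(\eps\sqrt\delta)\le qN^{3/160}\le N^{1/10}$, we may assume that $T\le N^{1/10}$.

On $\mathcal G$ we have $|\ln Z(\infty)-\ln(N\nu(0))|\le2\gamma<\eps$. Consider the event that the output exceeds $\ln(N\mu(0))+2\eps$. By (ii) and \eqref{chernoff}, its probabilities under $\nu=\mu$ and $\nu=\mu'$ differ by at least $1/4$. As $T^2\gamma\le N^{-1/20}$, Lemma \ref{hybrid} gives
$$
T\ge\frac c{\theta\sqrt\delta}\ge c\,\frac{\sqrt{q\ln h}}{\eps\sqrt\delta}.
$$
\end{proof}

For Theorem \ref{fixed} we implement \eqref{phase} in a different way. We use Bennett's acceptance ratio \cite{Ben}, and we convert probabilities into phases as in \cite{GAW}. As before, we may assume that $b\le q+\ln(2/\eps)$. We need the following known facts, in which reflections are controlled and $\eta\in(0,1/2)$.
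\begin{enumerate}
\item[(F1)] \cite{MNRS} The reflection about $\phi_\beta$ can be implemented on $\mathbb C^\Omega$ with error $\eta$ by $O(\delta^{-1/2}\ln(1/\eta))$ walk steps at the temperature $\beta$.
\item[(F2)] \cite{HW,AHN} With $\widetilde O(\sqrt q)$ such reflections one finds, with probability at least $0.99$, a net in $\mathcal T_n(b)$ with $n=\widetilde O(\sqrt q)$ and $\langle\phi_{\beta_{i-1}},\phi_{\beta_i}\rangle^2\ge c_0$ for all $i$. Here $c_0>0$ is an absolute constant.
\item[(F3)] \cite{YLC} If $|\langle\phi,\phi'\rangle|^2\ge c_0$, then $O(\ln(1/\eta))$ reflections about $\phi$ and $\phi'$ map $\phi$ to $\phi'$, up to a phase and an error $\eta$.
\item[(F4)] \cite{HW} Given one copy of $\phi$ and a projection $\mathsf P$, one can estimate $\|\mathsf P\phi\|^2$ to any fixed accuracy and restore $\phi$, with failure probability $\eta$. This takes $O(\ln(1/\eta))$ reflections about $\phi$ and about the range of $\mathsf P$.
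\item[(F5)] \cite{MW} Let $p$ be a Laurent polynomial of degree $d$ with $|p|\le1$ on the unit circle, and let $V$ be unitary. Then $p(V)$ is the upper left block of a circuit with $O(d)$ controlled calls to $V^{\pm1}$, in which only one-qubit gates depend on the coefficients of $p$.
\end{enumerate}

\begin{proof}[Proof of Theorem \emph{\ref{fixed}}]
Take the net from (F2). For $r>0$ put
$$
a_i(r):=\mathbb E_{\pi_{\beta_{i-1}}}\min\{1,e^{-\Delta_iE}/r\},\qquad
a_i'(r):=\mathbb E_{\pi_{\beta_i}}\min\{1,re^{\Delta_iE}\}.
$$
Then, for every $r$,
\begin{equation}\label{bennett}
\frac{Z(\beta_i)}{Z(\beta_{i-1})}=\frac{r\,a_i(r)}{a_i'(r)}.
\end{equation}
If $r$ equals the left-hand side, which lies in $[e^{-q},1]$, then the Cauchy--Schwarz inequality gives
$$
a_i(r)=a_i'(r)=\sum_x\min\{\pi_{\beta_{i-1}}(x),\pi_{\beta_i}(x)\}\ge\frac{c_0}2.
$$
The function $a_i$ is non-increasing and $1$-Lipschitz in $\ln r$, and $a_i(4/c_0)\le c_0/4$. The function $a_i'$ is non-decreasing.

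For $0\le f\le1$, a mean $\mathbb E_{\pi_\beta}f(E)$ equals $\|\mathsf P(\phi_\beta\otimes\ket0)\|^2$. Here $\mathsf P$, controlled by $x$, projects an additional qubit onto $\sqrt{f(E(x))}\ket0+\sqrt{1-f(E(x))}\ket1$. The corresponding reflection costs two energy queries.

We first pass through the net by (F3), and at each point we bisect in $\ln r$ by (F4). With $\widetilde O(n)$ reflections and probability at least $0.99$, this finds numbers $r_i$ with $|a_i(r_i)-c_0/4|\le c_0/8$. In particular $r_i>Z(\beta_i)/Z(\beta_{i-1})$, and both $a_i(r_i)$ and $a_i'(r_i)$ are at least $c_0/8$.

Let $a$ be one of these means and $\phi$ the corresponding vector. Then $\phi$ lies in the span of the eigenvectors of $V:=(2\proj\phi-I)(I-2\mathsf P)$ with eigenvalues $e^{\pm\ii t}$, where $\sin^2(t/2)=a$. Choose a $2\pi$-periodic cut-off $0\le\chi\le1$ with $|\chi^{(j)}|\le C^{j+1}(j!)^2$ for all $j$. We require it to equal $1$ where $\sin^2(t/2)\ge c_0/8$ and to vanish where $\sin^2(t/2)\le c_0/16$. For $|\kappa|\le K=13/\eps$ put
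$$
u(t):=\chi(t)\big(\sin^2(t/2)\big)^{\ii\kappa}.
$$
Cauchy's estimate on discs of radius $c/K$ gives $|u^{(j)}|\le C(CK)^j(j!)^2$. Hence the Fourier coefficients satisfy $|\hat u(m)|\le C\exp(-c\sqrt{|m|/K})$. A rescaled partial Fourier sum of degree $O(K\ln^2(K/\eta))$ is therefore bounded by $1$ and within $\eta^2$ of $u$. By (F5) and $|a^{\ii\kappa}|=1$, we can map $\phi$ to $a^{\ii\kappa}\phi$ with error $O(\eta)$, using the same sequence of reflections for all $\kappa$.

Now pass through the net a second time, with $\eta=c/n$, and attach the phases $r_i^{\ii\kappa}$, $a_i(r_i)^{\ii\kappa}$ and $a_i'(r_i)^{-\ii\kappa}$ on the way. By \eqref{bennett}, their product is $e^{-\ii\kappa F}$. The phases caused by (F3) do not depend on $\kappa$. We have used $\widetilde O(n/\eps)$ reflections, which we implement by (F1).

This realizes \eqref{phase}, up to a common phase and an error $1/10$, with $\widetilde O(\sqrt q/(\eps\sqrt\delta))$ queries. Step 3 of the proof of Theorem \ref{net} now succeeds with probability at least $8/\pi^2-0.12>2/3$.
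\end{proof}

\section{Application: Colourings and the Ising model}

Consider a graph with $m\ge3$ vertices and maximal degree at most $d$, where $d\ge2$. Let $P_\beta$ be the Glauber dynamics, which chooses a vertex uniformly and resamples its value from the conditional Gibbs distribution. A move changes the energy by a locally computable amount. If $E(x)$ is stored together with $x$, an energy query therefore amounts to reading a register.

\begin{corollary}\label{spin}
In each of the following cases,
$$
O\left(\frac{m\sqrt{\ln m}}{\eps}\right)
$$
queries suffice to estimate the given quantity. The constant depends only on $(d,k)$ and on $(d,b)$, respectively.
\begin{enumerate}
\item The number of proper $k$-colourings, if $k>2d$.
\item The partition function $Z(b)$ of the ferromagnetic Ising model, if $(d-1)\tanh(b/2)<1$. Here $\Omega=\{-1,1\}^m$, and $E$ counts the edges whose endpoints differ.
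\end{enumerate}
\end{corollary}

\begin{proof}
In case (1), let $\Omega$ be the set of all $k$-colourings and let $E$ count the monochromatic edges. In both cases $q=O(m)$, and we may take $h=dm$. By Theorem \ref{main} (1), it remains to check that $1/\delta=O(m)$, uniformly in $\beta\le b$.

In case (1) we use the usual coupling argument \cite{Jer}. At a given vertex, every colour has conditional weight at most $1$, and the total weight is at least $k-d$. Changing the colour of one neighbour raises one weight and lowers another. So the conditional law changes by at most $1/(k-d)$ in total variation. By path coupling, the expected Hamming distance contracts in one step by the factor $1-\delta$, where
$$
\delta=\frac1m\Big(1-\frac d{k-d}\Big).
$$
Such a contraction implies a spectral gap of at least $\delta$ \cite[Theorem 13.1]{LP}.

In case (2), $\pi_\beta$ is the Ising measure with coupling $\beta/2\le b/2$. By \cite[Theorem 1]{MS}, its continuous-time Glauber dynamics has a spectral gap bounded below by a positive number depending only on $d$ and $b$. The gap of $P_\beta$ is this gap divided by $m$.
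\end{proof}

\begin{remark}
For these problems, classical annealing \cite{SVV} uses $\widetilde O(m^2/\eps^2)$ steps, and the algorithm of \cite{CH} uses $\widetilde O(m^{5/4}/\eps)$ quantum walk steps. Corollary \ref{spin} makes the number of steps nearly linear in the size of the graph. Theorem \ref{main} (2) concerns black-box algorithms, so it does not exclude faster methods which use the structure of a particular model.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AHN} S. Arunachalam, V. Havl\'\i\v cek, G. Nannicini, K. Temme and P. Wocjan, Simpler (classical) and faster (quantum) algorithms for Gibbs partition functions, \emph{Quantum} 6 (2022).

\bibitem{BJY} A. Belovs, S. Jeffery and D. Yolcu, Taming quantum time complexity, \emph{Quantum} 8 (2024).

\bibitem{Ben} C. H. Bennett, Efficient estimation of free energy differences from Monte Carlo data, \emph{J. Comput. Phys.} 22 (1976).

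\bibitem{BBBV} C. H. Bennett, E. Bernstein, G. Brassard and U. Vazirani, Strengths and weaknesses of quantum computing, \emph{SIAM J. Comput.} 26 (1997).

\bibitem{Ber} M. V. Berry, Quantal phase factors accompanying adiabatic changes, \emph{Proc. R. Soc. Lond. A} 392 (1984).

\bibitem{BSVV} I. Bez\'akov\'a, D. \v Stefankovi\v c, V. Vazirani and E. Vigoda, Accelerating simulated annealing for the permanent and combinatorial counting problems, \emph{SIAM J. Comput.} 37 (2008).

\bibitem{BKS} S. Boixo, E. Knill and R. Somma, Fast quantum algorithms for traversing paths of eigenstates, arXiv:1005.3034.

\bibitem{CN} Z. Chen and G. Nannicini, A simple lower bound for the complexity of estimating partition functions on a quantum computer, preprint, 2024.

\bibitem{CEMM} R. Cleve, A. Ekert, C. Macchiavello and M. Mosca, Quantum algorithms revisited, \emph{Proc. R. Soc. Lond. A} 454 (1998).

\bibitem{CH} A. Cornelissen and Y. Hamoudi, A sublinear-time quantum algorithm for approximating partition functions, \emph{Proc. SODA} (2023).

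\bibitem{Cro} G. E. Crooks, Measuring thermodynamic length, \emph{Phys. Rev. Lett.} 99 (2007).

\bibitem{GAW} A. Gily\'en, S. Arunachalam and N. Wiebe, Optimizing quantum optimization algorithms via faster quantum gradient computation, \emph{Proc. SODA} (2019).

\bibitem{GLYYZ} H. Guo, H. Liu, X. Yang, Y. Yin and Y. Zhang, Optimal simulated annealing for partition function estimation, arXiv:2609.20337.

\bibitem{HW} A. W. Harrow and A. Y. Wei, Adaptive quantum simulated annealing for Bayesian inference and estimating partition functions, \emph{Proc. SODA} (2020).

\bibitem{Hub} M. Huber, Approximation algorithms for the normalizing constant of Gibbs distributions, \emph{Ann. Appl. Probab.} 25 (2015).

\bibitem{Jer} M. Jerrum, A very simple algorithm for estimating the number of $k$-colorings of a low-degree graph, \emph{Random Structures Algorithms} 7 (1995).

\bibitem{Kol} V. Kolmogorov, A faster approximation algorithm for the Gibbs partition function, \emph{Proc. COLT} (2018).

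\bibitem{LP} D. A. Levin and Y. Peres, \emph{Markov Chains and Mixing Times}, 2nd ed., Amer. Math. Soc., 2017.

\bibitem{MNRS} F. Magniez, A. Nayak, J. Roland and M. Santha, Search via quantum walk, \emph{SIAM J. Comput.} 40 (2011).

\bibitem{Mon} A. Montanaro, Quantum speedup of Monte Carlo methods, \emph{Proc. R. Soc. A} 471 (2015).

\bibitem{MS} E. Mossel and A. Sly, Exact thresholds for Ising--Gibbs samplers on general graphs, \emph{Ann. Probab.} 41 (2013).

\bibitem{MW} D. Motlagh and N. Wiebe, Generalized quantum signal processing, \emph{PRX Quantum} 5 (2024).

\bibitem{Sen} S. Senge, LAIF: Autoresearch for the rest of us. A framework for open computational problems, with its results of October and November 2026, arXiv:2612.01141.

\bibitem{Sep} H. Sepp\"al\"a, Optimal approximation rate of certain stochastic integrals, arXiv:0901.2777.

\bibitem{SVV} D. \v Stefankovi\v c, S. Vempala and E. Vigoda, Adaptive simulated annealing: a near-optimal connection between sampling and counting, \emph{J. ACM} 56 (2009).

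\bibitem{Sze} M. Szegedy, Quantum speed-up of Markov chain based algorithms, \emph{Proc. FOCS} (2004).

\bibitem{WCNA} P. Wocjan, C.-F. Chiang, D. Nagaj and A. Abeyesinghe, Quantum algorithm for approximating partition functions, \emph{Phys. Rev. A} 80 (2009).

\bibitem{YLC} T. J. Yoder, G. H. Low and I. L. Chuang, Fixed-point quantum search with an optimal number of queries, \emph{Phys. Rev. Lett.} 113 (2014).

\bibitem{Zha} M. Zhandry, How to record quantum queries, and applications to quantum indifferentiability, \emph{Proc. CRYPTO} (2019).

\end{thebibliography}

\end{document}
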